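\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[textwidth=17cm,textheight=22cm,centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\vep}{\varepsilon}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\rn}{\mathrm{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
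\newcommand{\tU}{\tilde U}
\newcommand{\Sing}{\mathrm{Sing}}

\begin{document}

\title[The singular limit of some Cauchy-Neumann problems]{On the singular limit of some nonlinear Cauchy-Neumann problems: free boundary regularity and generic uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the limit as $\delta\to0$ of nonnegative solutions to the fractional combustion model
\[
y^a\partial_tU-\nabla\cdot(y^a\nabla U)=0\ \text{ in }\{y>0\},\qquad \partial_y^aU=\delta^{-1}\beta(U/\delta)\ \text{ on }\{y=0\},
\]
where $(x,y)\in\RR^N\times(0,\infty)$ and $a\in(-1,1)$. For \emph{every} limit, with no assumption of nondegeneracy, minimality or monotonicity, we prove that the moving free boundary is a $C^{1,\alpha}$ hypersurface on which the sharp free boundary condition holds, outside a closed set of parabolic Hausdorff dimension at most $N$. This bound is attained. For compactly supported initial data we also prove a comparison principle for the limits. It implies that, for generic data, the whole family converges and its limit does not depend on $\beta$.
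\end{abstract}

\maketitle

\section{Introduction}
This paper describes the limit as $\delta\to0^+$ of the nonnegative solutions to
\begin{equation}\label{eq:P}
\begin{cases}
y^a\partial_tU_\delta-\nabla\cdot(y^a\nabla U_\delta)=0 &\text{ in }\{y>0\}\\
\partial_y^aU_\delta=\beta_\delta(u_\delta):=\delta^{-1}\beta(u_\delta/\delta) &\text{ on }\{y=0\}.
\end{cases}
\end{equation}
Here $N\ge1$, $a\in(-1,1)$, $X=(x,y)\in\RR^N\times[0,\infty)$ and $\partial_y^a:=\lim_{y\to0^+}y^a\partial_y$. We write $u,v$ for the traces of $U,V$ on $\{y=0\}$. The reaction satisfies
\begin{equation}\label{eq:beta}
\beta\in C^{0,1}(\RR),\qquad \beta>0\text{ in }(0,1),\qquad\beta=0\text{ elsewhere},\qquad\int_0^1\beta=\tfrac12,
\end{equation}
and we set $\Phi(u):=2\int_0^u\beta$ and $s:=\frac{1-a}2\in(0,1)$. Up to a constant, \eqref{eq:P} is the extension problem for $(\partial_t-\Delta)^su=-\beta_\delta(u)$, see \cite{NS,ST}. The number $1/\delta$ plays the role of the activation energy.

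For a fixed reaction, Audrito \cite{Aud} constructed H\"older continuous solutions to the Cauchy problem by elliptic regularization, and indicated the limit $\beta_\delta\to\frac12\delta_0$ as a motivation. Formally, the limit solves the \emph{parabolic thin one-phase problem}
\begin{equation}\label{eq:FB}
\begin{cases}
y^a\partial_tU-\nabla\cdot(y^a\nabla U)=0 &\text{ in }\{y>0\}\\
\partial_y^aU=0 &\text{ on }\{u>0\}\\
u/d^s=c_s &\text{ on }\partial\{u>0\},
\end{cases}
\qquad c_s^2:=\frac{2^{2s-1}\sin(\pi s)}{\pi s^2},
\end{equation}
where $d$ is the spatial distance to $\{u=0\}$. Its model solution is the planar front
\[
P(x_N,y):=c_s\,2^{-s}\Big(x_N+\sqrt{x_N^2+y^2}\Big)^s .
\]
We ask whether the limits really solve \eqref{eq:FB}, how regular the front $\partial\{u>0\}$ is, and whether the initial datum determines the limit.

Earlier work on \eqref{eq:FB} concerns stationary solutions and traveling waves. Minimizers of the stationary energy were introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}, and their free boundaries are studied in \cite{DR,DS,DSS,EKPSS}. For stationary solutions to \eqref{eq:P}, Petrosyan, Shi and Sire \cite{PSS} proved uniform $C^s$ bounds. They obtained the free boundary condition at points where the limit is assumed to be nondegenerate and to have a measure theoretic normal. Traveling waves for $N=1$, $a=0$ were built by Caffarelli, Mellet and Sire \cite{CMS}. We know of no earlier regularity or uniqueness theory for general time-dependent fronts.

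The local model $\partial_tu-\Delta u=-\beta_\delta(u)$ has a longer history. We refer to Caffarelli and V\'azquez \cite{CV} and Weiss \cite{W} for the passage to the limit, to Andersson and Weiss \cite{AW} for flat fronts, and to Kim \cite{Kim} and Petrosyan \cite{Pet} for comparison and uniqueness. The main obstacle there is that limits can be \emph{degenerate} (see also the discussion in \cite{AS}). In the stationary local case, degenerate points were treated by Kriventsov and Weiss \cite{KW}.

The same obstacle is present in \eqref{eq:P}. If $\theta_\delta\to1^-$ is chosen so that $\beta(\theta_\delta)=2s\delta$, then
\begin{equation}\label{eq:example}
U_\delta=\delta\theta_\delta+y^{2s}
\end{equation}
is a solution. Its trace tends to $0$, although $\Phi(u_\delta/\delta)\to1$. Thus a limit may vanish on a set that the energy counts as part of the positive phase, and a priori this could happen on a complicated set of positive measure. Our key step shows that it cannot: a limit which looks like \eqref{eq:example} at a single point has identically zero trace at all earlier times.

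\subsection{Functional setting}
We write $\BB_r:=\{|X|<r,\ y\ge0\}$, $\QQ_r:=\BB_r\times(-r^2,r^2)$ and $\QQ_r^-:=\BB_r\times(-r^2,0]$. The symbol $\QQ=\BB_R\times I$, with $I$ an open interval, denotes a generic cylinder. The intersections of these sets with $\{y=0\}$ are $B_r$, $Q_r$, $Q_r^-$ and $Q$. Points of $Q$ are written $z=(x,t)$, with $x=(x',x_N)$. H\"older spaces and the Hausdorff dimension $\dim_{\rm par}$ refer to the parabolic norm $\|(X,t)\|:=\max\{|X|,|t|^{1/2}\}$. In particular $\dim_{\rm par}Q=N+2$, and a regular front has dimension $N+1$. We set
\[
D_rz:=(rx,r^2t),\qquad U_{z_0,r}(X,t):=U(x_0+rx,ry,t_0+r^2t),\qquad \Delta_a:=\Delta+\tfrac ay\partial_y .
\]
We call $U$ \emph{caloric} if $U_t=\Delta_aU$ in $\{y>0\}$. The space $L^{2,a}$ is $L^2(y^a\rd X\rd t)$, and $U\in H^{1,a}$ means $U,U_t,\nabla U\in L^{2,a}$. When no measure is indicated, integrals containing a power of $y$ are taken in $(X,t)$, and the others in $(x,t)$ over $\{y=0\}$. Test functions need not vanish on $\{y=0\}$.

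The following notion is modeled on the one in \cite{W}.

\begin{defn}\label{def:sol}
Let $0\le U\in C^{s,s/2}_{loc}(\QQ)\cap H^{1,a}_{loc}(\QQ)$ and let $\chi:Q\to\{0,1\}$ be measurable, with $\chi=1$ a.e. in $\{u>0\}$. The pair $(U,\chi)$ is a \emph{variational solution} in $\QQ$ if there is a Radon measure $\nu\ge0$, supported in $\{u=0\}$, such that
\begin{gather}
\int y^a(U_t\eta+\nabla U\cdot\nabla\eta)=-\int\eta\rd\nu,\tag{E1}\label{E1}\\
2\int y^a(U_t\,\Psi\cdot\nabla U+\nabla U\cdot D\Psi\nabla U)=\int|\nabla U|^2\,\nabla\cdot(y^a\Psi)+\int\chi\,\mathrm{div}_x\Psi,\tag{E2}\label{E2}\\
2\int y^a(U_t^2\varphi+U_t\nabla U\cdot\nabla\varphi)\le\int y^a|\nabla U|^2\varphi_t+\int\chi\varphi_t,\tag{E3}\label{E3}
\end{gather}
for all $\eta,\varphi\in C_c^\infty(\QQ)$ with $\varphi\ge0$, and all $\Psi\in C_c^\infty(\QQ;\RR^{N+1})$ tangent to $\{y=0\}$.
\end{defn}

By approximation, \eqref{E1} holds for every continuous, compactly supported $\eta$ with $\nabla\eta\in L^{2,a}$. Adding a constant to $\chi$ does not change \eqref{E2} or \eqref{E3}.

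We fix an arbitrary $\alpha\in(0,1)$. A point of the free boundary $\Gamma:=Q\cap\partial\{u>0\}$ is \emph{regular} if, after a rotation in $x$, it has a neighborhood in which $\{u>0\}=\{x_N>g(x',t)\}$ with $g\in C^{1+\alpha,(1+\alpha)/2}$, and
\begin{equation}\label{eq:expansion}
U(x_1+x,y,t_1)=P(x\cdot e,y)+o(|X|^s)
\end{equation}
at each point $(x_1,t_1)$ of the graph, where $e$ is the inner spatial normal. The remaining points of $\Gamma$ form a relatively closed set $\Sing$.

\subsection{Main results}
The first theorem is local and applies to all limits.

\begin{thm}\label{thm:main}
Let $N\ge1$, $a\in(-1,1)$ and let $\beta$ satisfy \eqref{eq:beta}. Let $\delta_k\to0$ and let $U_{\delta_k}\in H^{1,a}_{loc}(\QQ)$ be nonnegative, locally uniformly bounded weak solutions to \eqref{eq:P} in $\QQ$. Then, along a subsequence, $U_{\delta_k}\to U$ locally uniformly and $\Phi(u_{\delta_k}/\delta_k)\to\chi$ in $L^1_{loc}$, where $(U,\chi)$ is a variational solution. Every variational solution has the following properties.

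\smallskip
\noindent{\rm(i)} There is $T_*\in[\inf I,\sup I]$ such that $u=0$ and $\chi=1$ a.e. for $t<T_*$, while $\chi=\one_{\{u>0\}}$ a.e. for $t>T_*$.

\smallskip
\noindent{\rm(ii)} $\dim_{\rm par}\Sing\le N$. In particular, if $N\ge2$, then for a.e. $t$ the time slice of $\Sing$ has Hausdorff dimension at most $N-2$. If $N=1$, the set of singular times has dimension at most $\frac12$.
\end{thm}

The time $T_*$ is needed because of \eqref{eq:example}, and the bound $N$ is attained (Remark \ref{rem:sharp}).

We turn to the Cauchy problem. Let $\mathcal T$ be the set of nonnegative, compactly supported $U_0\in C^s(\overline{\RR^{N+1}_+})$ with $\int y^a|\nabla U_0|^2\rd X<\infty$. For $U_0\in\mathcal T$, problem \eqref{eq:P} has a bounded solution $U_\delta\ge0$ for $t>0$ with initial datum $U_0$ (see \cite{Aud}), and it is unique because $\beta$ is Lipschitz. A \emph{limit solution} with datum $U_0$ is a locally uniform limit of $U_{\delta_k}$, for some $\delta_k\to0$ and some $\beta$ as in \eqref{eq:beta}. For $U_0,V_0\in\mathcal T$ we write $U_0\prec V_0$ if $U_0<V_0$ on $\mathrm{supp}\,U_0$.

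\begin{thm}\label{thm:Cauchy}
Every $U_0\in\mathcal T$ has a limit solution. Each limit solution $U$ belongs to $C^{s,s/2}(\overline{\RR^{N+1}_+}\times[0,\infty))$, and $(U,\one_{\{u>0\}})$ is a variational solution for $t>0$. Hence $U$ solves \eqref{eq:FB} pointwise outside a closed set of parabolic dimension at most $N$. If $U$ and $V$ are limit solutions with data $U_0\prec V_0$, then $U\le V$.
\end{thm}

\begin{cor}\label{cor:unique}
Let $\{U_0^\lambda\}\subset\mathcal T$ be a one-parameter family, monotone with respect to $\prec$. For all but countably many $\lambda$, the limit solution with datum $U_0^\lambda$ is unique. That is, the whole family $U_\delta$ converges and its limit does not depend on $\beta$. The same holds for every $U_0\in\mathcal T$ such that $U_0\prec R^sU_0(\cdot/R)$ for all $R>1$.
\end{cor}

For instance, the corollary applies to the family $(U_0-\lambda)_+$, $\lambda>0$, for any $U_0\in\mathcal T$.

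Several of our tools come from earlier work. The monotonicity formula is the thin version of the one in \cite{W}, and the uniform H\"older bound follows the blow-up scheme of \cite{NTTV}. For flat fronts we use the hodograph variable and the barriers of \cite{DR,DS,DSS}. We replace their Harnack inequality by half-relaxed limits \cite{BP} and by the fact that the angular mean of the linearized solution solves the ordinary heat equation. At points of highest density we use a parabolic form (cf. \cite{Poon}) of the frequency function of Varvaruca and Weiss \cite{VW}. The idea that almost one-dimensional frequency blow-ups converge strongly is taken from \cite{KW}, and the dimension reduction is in the spirit of \cite{Wh,FRS}.

These tools give no information on the size of the set where the solution looks like $y^{2s}$. For that set we prove a decay estimate and a growth estimate for the mass of $u+1-\chi$. The two are compatible only if this mass is zero.

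\subsection{Structure of the paper}
Section \ref{sec:Holder} contains the compactness lemma, the monotonicity formula and the optimal uniform H\"older bound. Blow-ups are studied in Section \ref{sec:blowup} and flat fronts in Section \ref{sec:flat}. The rigidity of the state $y^{2s}$ is proved in Section \ref{sec:top}, and the remaining singular points are estimated in Section \ref{sec:dim}. The main results follow in Section \ref{sec:proofs}. The Appendix collects the standard facts (A1)--(A6) that we use.

\section{Compactness and uniform H\"older estimates}\label{sec:Holder}
The goal of this section is the following estimate.

\begin{prop}\label{prop:Holder}
There is $C=C(N,a,\beta)$ such that, for every $\delta>0$, every nonnegative weak solution to \eqref{eq:P} in $\QQ_1$ satisfies
\[
[U_\delta]_{C^{s,s/2}(\QQ_{1/2})}\le C\big(1+\|U_\delta\|_{L^\infty(\QQ_1)}\big).
\]
For $U_0\in\mathcal T$, the solutions to the Cauchy problem are bounded in $C^{s,s/2}(\overline{\RR^{N+1}_+}\times[0,\infty))$, uniformly in $\delta$.
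\end{prop}

The proof rests on a Liouville theorem for variational solutions, so we begin with their basic properties.

\subsection{Compactness and monotonicity}

\begin{lem}\label{lem:compact}
Let $U_k\ge0$ be bounded in $C^{s,s/2}_{loc}(\QQ)$. Assume one of the following:

\noindent$\bullet$ $(U_k,\chi_k)$ are variational solutions;

\noindent$\bullet$ $U_k$ solves \eqref{eq:P} with reaction $\ell_k^{-2}\beta_{\delta_k}$, where $\delta_k\to0$ and either $\ell_k\equiv1$ or $\ell_k\to\infty$, and we set $\chi_k:=1-\ell_k^{-2}(1-\Phi(u_k/\delta_k))$.

\noindent Then there is a variational solution $(U,\chi)$ such that, along a subsequence, $U_k\to U$ locally uniformly and weakly in $H^{1,a}_{loc}$, $\nabla U_k\to\nabla U$ in $L^{2,a}_{loc}$, and $\chi_k\to\chi$ in $L^1_{loc}$.
\end{lem}

From now on, convergence of pairs is meant in this sense.

\begin{proof}
In both cases $(U_k,\chi_k)$ satisfies \eqref{E1}--\eqref{E3}, with $\nu_k\ge0$ supported in $\{u_k\le o(1)\}$; see (A6). Testing \eqref{E1} with $U_k\phi^2$ and \eqref{E3} with $\phi^2$, we bound $U_k$ in $H^{1,a}_{loc}$ in terms of its local supremum. Then $\nu_k$ is locally bounded as well. Along a subsequence $U_k\to U$ locally uniformly, and $U$ satisfies \eqref{E1}. Testing the equation of $U_k-U$ with $(U_k-U)\phi^2$ gives the strong convergence of the gradients.

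For $\chi_k$ we argue as in Allard's strong constancy lemma \cite{All}. Let $\phi\in C_c^\infty(Q)$. By \eqref{E2},
\[
\nabla_x(\phi\chi_k)=\mathrm{div}_xA_k+b_k,
\]
where $A_k$ converges in $L^1$, $b_k$ is bounded in $L^1$, and both vanish outside $\mathrm{supp}\,\phi$. Apply $\Delta_x^{-1}\mathrm{div}_x$. The contribution of $A_k$ converges in measure, by the weak $(1,1)$ estimate for singular integrals. The contribution of $b_k$ is a convolution in $x$ with a locally integrable kernel. Since $0\le\chi_k\le1$, the $\chi_k$ are therefore equicontinuous in $L^1_{loc}$ under translations in $x$.

Next, for $0\le\phi\in C_c^\infty(\BB_R)$, \eqref{E3} shows that $t\mapsto\int y^a|\nabla U_k|^2\phi\rd X+\int\chi_k\phi\rd x$ is bounded in $BV_{loc}(I)$. The first term converges in $L^1_{loc}(I)$, so the second one is precompact. Hence the mollifications of $\chi_k$ in $x$ are precompact in $L^1_{loc}(Q)$, and so is $\chi_k$.

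Now \eqref{E2} and \eqref{E3} pass to the limit, the latter by lower semicontinuity. The property $\chi\in\{0,1\}$ needs a proof only when $\ell_k\equiv1$. In that case the bound on $\nu_k=\beta_{\delta_k}(u_k)$ shows that, for each $\sigma>0$, the set $\{\sigma\le u_k/\delta_k\le1-\sigma\}$ has locally measure $O(\delta_k)$.
\end{proof}

\begin{rem}\label{rem:models}
(a) If $u=0$ in an open set, then (A1) allows us to integrate by parts there. So \eqref{E2} and \eqref{E3} hold as equalities with $\chi$ replaced by $0$. Subtracting, we find $\nabla_x\chi=0$ and $\chi_t\le0$ in that set.

(b) The pair $(P,\one_{\{x_N>0\}})$ is a variational solution. Write $(x_N,y)=r(\cos\theta,\sin\theta)$ and $p:=\cos^2(\theta/2)$. Then $P_N=P_r=sP/r$ and $|\nabla P|^2=s^2P^2/(pr^2)$. By the divergence theorem, \eqref{E2} reduces to the identity
\[
\int_{\{r=1\}}y^a\big(2P_NP_r-|\nabla P|^2\cos\theta\big)\rd\theta=c_s^2s^22^{a}\int_0^1p^{s-1}(1-p)^{-s}\rd p=1 .
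\]
\end{rem}

Let $(U,\chi)$ be a variational solution and let $0\le\varphi\in C^2_c(\QQ)$ be even in $y$. Adding \eqref{E3} to \eqref{E2} with $\Psi=\nabla\varphi$, we get
\begin{equation}\label{eq:master}
B_\varphi(U)+\int(1-\chi)(\varphi_t+\Delta_x\varphi)\le0,
\end{equation}
where
\[
B_\varphi(U):=\int y^a\Big[2\varphi\,(U_t+\nabla U\cdot\nabla\log\varphi)^2+2\varphi\,\nabla U\cdot(D^2\log\varphi)\nabla U-|\nabla U|^2(\varphi_t+\Delta_a\varphi)\Big].
\]

Fix $z_0\in Q$ and translate it to the origin. Let $\zeta(X)$ be a radial cut-off with small support, equal to $1$ near $0$. For large $\tau$ we set
\[
\tU(Y,\tau):=e^{s\tau/2}(\zeta U)(e^{-\tau/2}Y,-e^{-\tau}),\qquad G(X,t):=(4\pi|t|)^{-N/2}e^{-|X|^2/(4|t|)} .
\]
Let $\fm:=y^aG(\cdot,-1)\rd X$ and $\fm_0:=G(\cdot,0,-1)\rd x$; the latter is a probability measure. For functions of $Y$, the symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\fm)$. We define
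\[
\cA(f):=\|\nabla f\|^2-\tfrac s2\|f\|^2,\qquad\rH(\tau):=\|\tU\|^2,\qquad\rR(\tau):=\int_{\{y=0,\ t=-e^{-\tau}\}}\zeta^2(1-\chi)\,G\rd x .
\]
We add a subscript $z_0$ when the base point matters. The letter $\omega$ denotes a function $C\exp(-ce^\tau)$, whose constants may change from line to line.

\begin{lem}\label{lem:Weiss}
There is a nonincreasing function $\rE(\tau)$ such that
\begin{equation}\label{eq:Weiss}
\big|\tfrac12\rH'+\cA(\tU)\big|\le\omega,\qquad\big|\rE-\cA(\tU)+\rR\big|\le\omega,\qquad\rE'\le-2\|\tU_\tau\|^2 .
\end{equation}
The constants are locally uniform in $z_0$, and depend on $U$ only through a local bound on its supremum.
\end{lem}

\begin{proof}
We first disregard the terms containing derivatives of $\zeta$. Let $\vartheta(t)\ge0$ be a test function. Since $u\nu=0$, testing \eqref{E1} with $\vartheta\zeta^2UG$ gives $\frac12\rH'=\langle\tU,\tU_\tau\rangle=-\cA(\tU)$. We also have
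\[
G_t+\Delta_xG=0\ \text{ on }\{y=0\},\qquad G_t+\Delta_aG=-\tfrac{1-s}{|t|}G,\qquad D^2\log G=-\tfrac1{2|t|}\mathrm{Id}.
\]
Hence \eqref{eq:master} with $\varphi=\vartheta\zeta^2G$ reads
\[
\big(\|\nabla\tU\|^2-\rR\big)'\le-2\|\tU_\tau-\tfrac s2\tU\|^2+s\|\nabla\tU\|^2=-2\|\tU_\tau\|^2+\tfrac s2\rH' .
\]

The disregarded terms live on $\mathrm{supp}\,\nabla\zeta$, where $G$ and its derivatives are bounded by $\omega$. In the first identity, and under the derivative in the last display, they involve only $U^2$ after an integration by parts. So they are bounded by $\omega$. The remaining ones are bounded by $\omega(1+\int_{\mathrm{supp}\,\zeta}y^a(U_t^2+|\nabla U|^2)\rd X)$. By the local energy bounds, the integral of this quantity over $(\tau,\infty)$ is again bounded by $\omega$, and we include that integral in $\rE$.
\end{proof}

Set $\cZ_{z_0}V:=(x-x_0)\cdot\nabla_xV+yV_y+2(t-t_0)V_t$. We say that $V$ is \emph{$\kappa$-homogeneous about $z_0$} if $\cZ_{z_0}V=\kappa V$ for $t<t_0$. Where $\zeta=1$ we have $\tU_\tau=-\frac12e^{s\tau/2}(\cZ_{z_0}U-sU)$.

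\begin{rem}\label{rem:split}
If $V$ is $\kappa$-homogeneous about $0$ and about $(\hat x,\hat t)$ with $\hat t<0$, then $V_t=0$ and $\hat x\cdot\nabla_xV=0$ for $t<0$. Indeed, $\hat x\cdot\nabla_xV+2\hat tV_t=0$ for $t<\hat t$, and the two terms have different homogeneities.
\end{rem}

\subsection{Proof of Proposition \ref{prop:Holder}}

\begin{lem}\label{lem:Liouville}
Let $(V,1)$ be a variational solution in $\overline{\RR^{N+1}_+}\times\RR$ with finite $C^{s,s/2}$ seminorm. Then $V$ is constant.
\end{lem}

\begin{proof}
By (A1) and scaling, if $v>0$ for $t<T$, then $V$ is constant for $t<T$. We may thus assume that $v(0)=0$, and then $v$ also has zeros at negative times.

At any zero of $v$ we may take $\zeta\equiv1$ and $\omega=0$ in Lemma \ref{lem:Weiss}, because $V$ has polynomial growth. Then $\rH$ is bounded on $\RR$ and $\rH'=-2\rE$ is nondecreasing. So $\rE\equiv0$, and $V$ is $s$-homogeneous about that zero. By Remark \ref{rem:split}, for $t<0$ the function $V$ is independent of $t$, and $\{v=0\}$ is a linear subspace of $\RR^N$ along which $V$ is invariant. Let $j$ be its codimension.

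If $j\ge1$, then $V$ is a positive homogeneous solution in $\overline{\RR^{j+1}_+}\setminus\{0\}$ with $\partial_y^aV=0$. Integrating the equation over the half-sphere gives $s(s+j-1+a)=0$, that is $j=s$, which is absurd. So $j=0$ and $V=cy^s$ for $t<0$. The equation forces $c=0$, and then $V\equiv0$ by (A2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Holder}]
By (A6), after shrinking the cylinder we may assume that the seminorm in $\QQ_1$ is finite. Put $d(Z):=1-\|Z\|$. If the estimate fails, there are solutions $U_k$, with parameters $\delta_k$, such that
\[
L_k:=\sup_{Z\ne Z'}\min\{d(Z),d(Z')\}^s\,\frac{|U_k(Z)-U_k(Z')|}{\|Z-Z'\|^s}\ge k\,(1+\|U_k\|_\infty).
\]
Choose $Z_k,Z_k'$ realizing at least half of $L_k$. Let $d_k$ be the corresponding minimum, $r_k:=\|Z_k-Z_k'\|$ and $\ell_k:=L_kd_k^{-s}$. Then $r_k/d_k\to0$ and $\ell_k\to\infty$. Rescale $U_k$ by $r_k$ around $Z_k$ and divide by $\ell_kr_k^s$. The resulting functions $V_k$ have seminorm at most $1+o(1)$ on compact sets. Along a subsequence, $V_k-V_k(0)$ converges to a nonconstant function.

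If $y(Z_k)/r_k\to\infty$, the limit is an entire sublinear solution of the heat equation, a contradiction. Otherwise we center the rescaling on $\{y=0\}$. Then $V_k$ solves \eqref{eq:P} with reaction $\ell_k^{-2}\beta_{\delta_k'}$, where $\delta_k':=\delta_k/(\ell_kr_k^s)$. Suppose that $\inf\delta_k'>0$, or that $\delta_k'\to0$ and $V_k(0)\to\infty$. Then the reaction tends to $0$ locally uniformly, and the limit is constant by (A1). In the remaining case, Lemma \ref{lem:compact} gives a variational solution $(V,1)$, which is constant by Lemma \ref{lem:Liouville}. So we reach a contradiction in every case.

For the Cauchy problem we repeat the argument with $d\equiv1$. The only new case is that the initial time stays at bounded distance after rescaling. The limit is then globally H\"older continuous and has a constant initial value $c$. If it solves a linear problem, it equals $c$ by uniqueness. If it is a variational solution and $c=0$, it vanishes by (A2). If it is a variational solution and $c>0$, it stays positive for a fixed time. During that time it solves the Neumann problem and equals $c$, and we iterate.
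\end{proof}

\section{Blow-up limits}\label{sec:blowup}
Let $(U,\chi)$ be a variational solution and let $u(z_0)=0$. Then $\rH$ is bounded, so $\rE$ is bounded below by \eqref{eq:Weiss}. We define the \emph{density}
\[
\Theta(z_0):=1+\lim_{\tau\to\infty}\rE_{z_0}(\tau).
\]
A \emph{blow-up} at $z_0$ is a limit of $(r^{-s}U_{z_0,r},\chi_{z_0,r})$ along a sequence $r\to0$. We prove the following.

\begin{prop}\label{prop:blowup}
Let $(V,\chi_0)$ be a blow-up at a zero $z_0$ of $u$.

\smallskip
\noindent{\rm(i)} $V$ is $s$-homogeneous about $0$, and $\Theta(z_0)=\int\chi_0(x,t)G(x,0,t)\rd x$ for a.e. $t<0$. If $V=0$ for $t<0$, then $\Theta(z_0)\in\{0,1\}$.

\smallskip
\noindent{\rm(ii)} Suppose that, for $t<0$, the set $\{v>0\}$ either contains $\{x_N>0\}$ or is contained in it. Then, for $t<0$, either $V=0$ or $(V,\chi_0)=(P,\one_{\{x_N>0\}})$.

\smallskip
\noindent Moreover, let $(U_k,\chi_k)\to(U,\chi)$ be variational solutions, with densities $\Theta_k$.

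\smallskip
\noindent{\rm(iii)} If $u_k(z_k)=0$ and $z_k\to z_0$, then $\limsup\Theta_k(z_k)\le\Theta(z_0)$.

\smallskip
\noindent{\rm(iv)} If $\Theta(z_0)<\frac12$, then $z_0$ has a neighborhood in which $u=\chi=0$, and $u_k=\chi_k=0$ for large $k$. In particular $\Theta\ge\frac12$ on $\Gamma$.
\end{prop}

We first show that homogeneous solutions with nested positivity sets are proportional.

\begin{lem}\label{lem:Picone}
Let $(V_1,\chi_1)$ and $(V_2,\chi_2)$ be variational solutions in $\{t<0\}$, globally $C^{s,s/2}$ and $s$-homogeneous about $0$. Assume $V_2\not\equiv0$ and $\{v_1>0\}\subset\{v_2>0\}$. Then $V_1=\lambda V_2$ for some $\lambda\ge0$, and $\nabla_x(\chi_1-\lambda^2\chi_2)=0$.
\end{lem}

\begin{proof}
Let $f_i:=V_i(\cdot,-1)$, and write $\cA(\cdot,\cdot)$ for the bilinear form of $\cA$. By \eqref{E1} and homogeneity, $\cA(f_i,f)=0$ for every continuous $f\in H^1(\fm)$ which vanishes at the zeros of the trace of $f_i$. Thus $\cA(f_1)=0$ and $\cA(f_2,f_1^2/(f_2+\sigma))=0$ for $\sigma>0$. Subtracting, we obtain Picone's identity
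\[
\int(f_2+\sigma)^2\Big|\nabla\frac{f_1}{f_2+\sigma}\Big|^2\rd\fm=\frac s2\int\frac{\sigma f_1^2}{f_2+\sigma}\rd\fm .
\]
Since $f_2>0$ in $\{y>0\}$, letting $\sigma\to0$ shows that $f_1/f_2$ is constant. The last claim follows by subtracting the two identities \eqref{E2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blowup}]
(i) By \eqref{eq:Weiss}, $\int^\infty\|\tU_\tau\|^2\rd\tau<\infty$, which gives the homogeneity. It also shows that the integrals of $\rH'$, and hence of $\cA(\tU)$, over intervals of fixed length tend to $0$. So the averages of $\rR$ tend to $1-\Theta(z_0)$, which is the formula. The last claim follows from Remark \ref{rem:models}(a).

(ii) Lemma \ref{lem:Picone} gives $V=\lambda P$ and $\nabla_x(\chi_0-\lambda^2\one_{\{x_N>0\}})=0$. Since $\chi_0\in\{0,1\}$, either $\lambda=0$, or $\lambda=1$ and $\chi_0=\one_{\{x_N>0\}}$.

(iii) For fixed $\tau$, the integral of $\cA(\tU)-\rR$ over $(\tau,\tau+1)$ is continuous with respect to the solution and to the base point. The claim follows from \eqref{eq:Weiss} by letting first $k\to\infty$ and then $\tau\to\infty$.

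(iv) We first prove a dichotomy. \emph{If all zeros of $u$ in an open cylinder $O\subset Q$ have density less than $\frac12$, then either $u>0$ in $O$, or $u=\chi=0$ in $O$.}

Let $z_1,z_2\in O$ with $u(z_1)>0$ and $t_2>t_1$. Move a small closed spatial ball along the segment from $z_1$ to $z_2$. If the resulting tube contained a zero of $u$, we could pick an earliest one. Its blow-ups would have $\chi_0=1$ on a half-space for all $t<0$, so its density would be at least $\frac12$. Hence $u(z_2)>0$. It follows that $O\cap\{u>0\}=O\cap\{t>t_*\}$ for some $t_*$.

For $t<t_*$, Remark \ref{rem:models}(a) and the bound on the density give $\chi=0$. Suppose that $O$ contains a point $(x,t_*)$, and blow up there. By (A1), $U\le Cy^{2s}$ nearby for $t\le t_*$. So $V=0$ for $t\le0$, and then for all $t$ by (A2). But $\chi_0=\one_{\{t>0\}}$, which contradicts Remark \ref{rem:models}(a). This proves the dichotomy.

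By (iii), there is a cylinder $O\ni z_0$ in which the dichotomy applies to $u$, and to $u_k$ for large $k$. Since $u(z_0)=0$, we get $u=\chi=0$ in $O$. Since $\chi_k\to0$ in $L^1(O)$, the same holds for $(u_k,\chi_k)$.
\end{proof}

\section{Regularity of flat free boundaries}\label{sec:flat}
We say that $(U,\chi)$ is \emph{$\vep$-flat} in $\QQ_r^-$, in the direction of a unit vector $e\in\RR^N$, if
\[
P(x\cdot e-\vep r,y)\le U\le P(x\cdot e+\vep r,y)\ \text{ in }\QQ_r^-,\qquad\chi=0\ \text{ a.e. in }Q_r^-\cap\{x\cdot e<-\vep r\}.
\]
In this section we show that flatness implies regularity.

\begin{prop}\label{prop:flat}
There is $\vep_0=\vep_0(N,a,\alpha)>0$ with the following property. If a variational solution is $\vep_0$-flat in $\QQ_1^-$, then all points of $\Gamma\cap Q_{1/8}\cap\{t<0\}$ are regular. Moreover, if some blow-up at $z_0$ equals $(P,\one_{\{x_N>0\}})$ for $t<0$, then all points of $\Gamma\cap\{t<t_0\}$ close enough to $z_0$ are regular.
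\end{prop}

\begin{lem}\label{lem:improve}
(Improvement of flatness) There are $\vep_1,\rho\in(0,1)$ and $C>0$, depending only on $N,a,\alpha$, with the following property. Let $(U,\chi)$ be $\vep$-flat in $\QQ_1^-$ in the direction $e_N$, with $\vep\le\vep_1$, and let $0\in\partial\{u(\cdot,0)>0\}$. Then $(U,\chi)$ is $\rho^\alpha\vep$-flat in $\QQ_\rho^-$, in a direction $e$ with $|e-e_N|\le C\vep$.
\end{lem}

\begin{proof}
It suffices to take $\vep_k$-flat solutions $(U_k,\chi_k)$ with $\vep_k\to0$ and to prove the conclusion along a subsequence, with universal $\rho$ and $C$. We use polar coordinates $(r,\theta)$ in the $(x_N,y)$-plane and call $\{r=0\}$ the \emph{edge}. For $y>0$ define $\xi_k$ by $U_k=P(\xi_k,y)$, that is
\begin{equation}\label{eq:hodograph}
\xi_k=p-\frac{y^2}{4p},\qquad p=(U_k/c_s)^{1/s}.
\end{equation}
Flatness says that $w_k:=(\xi_k-x_N)/\vep_k$ takes values in $[-1,1]$. On $\QQ_1^-$ define the half-relaxed limits
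\[
w^*(Z):=\limsup_{k\to\infty,\ Z'\to Z}w_k(Z'),\qquad w_*(Z):=\liminf_{k\to\infty,\ Z'\to Z}w_k(Z').
\]

\emph{Step 1: the limit away from the edge.} On compact sets that avoid the edge, $(U_k-P)/\vep_k=w_kP_N(1+o(1))$. There, for large $k$, both $U_k-P$ and $P_N$ are caloric, with zero Neumann data for $x_N>0$ and zero trace for $x_N<0$. By (A1), a subsequence of $w_k$ converges, locally uniformly off the edge, to a function $w$ which is smooth and even in $y$. It solves $y^aP_N^2w_t=\nabla\cdot(y^aP_N^2\nabla w)$. The weight is a multiple of $r^{-1}m(\theta)$, where $m$ is the probability density on $(0,\pi)$ proportional to $\sin^a\theta\cos^{4s}(\theta/2)$. Hence
\[
w_t=\Delta_{x'}w+w_{rr}+r^{-2}m^{-1}(mw_\theta)_\theta .
\]
In particular, the mean $\bar w(x',r,t):=\int_0^\pi w\,m\rd\theta$ solves the ordinary heat equation in $\{r>0\}$.

In the variable $\cos\theta$, the angular operator is the Jacobi operator with parameters $(-s,s)$. Its eigenvalues are $j(j+1)$, $j\ge0$. So $J:=\|w-\bar w\|_{L^2(m\rd\theta)}\le1$ satisfies $J_t\le\Delta_{x'}J+J_{rr}-2r^{-2}J$ where it is positive. Fix $\alpha'\in(\alpha,1)$. For $t\le t_0$ and any $\sigma>0$, the function
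\[
K_1\big(|x'-x_0'|^2+t_0-t\big)+K_2r^{1+\alpha'}+\sigma/r
\]
is a supersolution if $K_2/K_1$ is large, because $\alpha'(1+\alpha')<2$. Taking $K_1$ large, comparing and letting $\sigma\to0$, we get $J\le K_2r^{1+\alpha'}$ in $\QQ_{7/8}^-$. Applying (A1) to $P_N(w-\bar w)$ at scale $r$, we conclude that
\begin{equation}\label{eq:angular}
|w-\bar w|\le Cr^{1+\alpha'}\quad\text{ in }\QQ_{3/4}^-.
\end{equation}

\emph{Step 2: the condition on the edge.} Let $z_0$ lie on the edge, let $\psi(x',t)$ be smooth and let $b>0$. We claim that, in a backward neighborhood of $z_0$, the function $\psi-br$ cannot touch $w^*$ from above at $z_0$, and $\psi+br$ cannot touch $w_*$ from below at $z_0$.

Assume the contrary; upper signs refer to the first case. We replace $\psi$ by $\psi\pm(|x'-x_0'|^2+t_0-t)$. Let $d_k(\cdot,t)$ be the signed distance to $\{x_N=-\vep_k\psi(\cdot,t)\}$, positive above it. Then $d_k=x_N+\vep_k\psi+O(\vep_k^2)$ and $|\Delta d_k|+|\partial_td_k|\le C_\psi\vep_k$. For $|c|\le1$ and $K:=C_\psi+1$ set
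\[
D:=d_k+c\,\vep_k,\qquad R:=\sqrt{D^2+y^2},\qquad V_k:=P(D,y)\big[1\mp\vep_k(\tfrac{sb}2+KR)\big].
\]
Since $\Delta_a(rP)=2P/r$ and $P_N=sP/r$, for large $k$ we have
\[
\pm(\partial_t-\Delta_a)V_k\ge2\vep_k(K-C_\psi)\,P(D,y)/R .
\]
So $V_k$ is a strict supersolution (subsolution) wherever it is positive, and it is smooth and even in $y$ there.

Let $\lambda^s$ denote the square bracket in the definition of $V_k$. By \eqref{eq:hodograph}, $V_k=P(\Xi_k,y)$ with $\Xi_k=\lambda\frac{R+D}2-\lambda^{-1}\frac{R-D}2$. Thus $\Xi_k$ is continuous up to $\{y=0\}$, and uniformly
\[
(\Xi_k-x_N)/\vep_k\to\psi+c\mp r\big(\tfrac b2+\tfrac Ksr\big).
\]
For $c=0$ this limit touches $w^*$ (respectively $w_*$) strictly at $z_0$, in a small closed backward cylinder $\mathcal N$. Hence we can choose $c=c_k\to0$ such that $\pm(\Xi_k-\xi_k)$ has infimum $0$ in $\mathcal N\cap\{y>0\}$. A minimizing sequence accumulates at a point $Z_k$, and $Z_k\to z_0$. In particular $\pm(V_k-U_k)\ge0$ in $\mathcal N$, with equality at $Z_k$. We fix a large $k$ and exclude every possible position of $Z_k$.

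If $V_k(Z_k)>0$, both functions are smooth near $Z_k$, and even in $y$ if $Z_k\in\{y=0\}$. This contradicts the strict differential inequality.

If $y=0$ and $D<0$ at $Z_k$, then $\pm(V_k-U_k)\ge c'y^{2s}$ near $Z_k$ for some $c'>0$, by (A3). On the other hand $P_N(\xi,y)\le Cy^{2s}$ for $\xi$ near $\Xi_k(Z_k)<0$. So $\Xi_k-\xi_k$ cannot tend to $0$ along the minimizing sequence.

If $y=D=0$ at $Z_k$, we blow up $U_k$ at $Z_k$. In the second case, after a rotation, the blow-up is at least $(1+\frac{sb}2\vep_k)P$ for $t<0$. This contradicts Proposition \ref{prop:blowup}(ii). In the first case it is at most $(1-\frac{sb}2\vep_k)P$, so it vanishes, and the density at $Z_k$ is $0$ or $1$. Now $u_k=0$ in $\mathcal N\cap\{D<0\}$, and $\chi_k=0$ in $\{x_N<-\vep_k\}$. By Remark \ref{rem:models}(a), $\chi_k=0$ in $\mathcal N\cap\{D<0\}$ near $Z_k$, so the density is $0$. By Proposition \ref{prop:blowup}(iv) and (A1), $U_k\le Cy^{2s}$ near $Z_k$. Then \eqref{eq:hodograph} gives $\limsup_{Z\to Z_k}\xi_k(Z)<0=\Xi_k(Z_k)$, a contradiction. The claim is proved.

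\smallskip
\emph{Step 3: conclusion.} Extend $\bar w$ evenly to $r<0$. Let $\bar w^*$ and $\bar w_*$ be its extensions to $\{r=0\}$ by the values of $w^*$ and $w_*$. They are upper and lower semicontinuous, respectively.

Let $\sigma>0$. Suppose that a smooth function $\phi$ touches $\bar w^*+\sigma|r|$ from above at a point of $\{r=0\}$. Symmetrizing $\phi$ in $r$ and using \eqref{eq:angular}, we see that $\phi(x',0,t)-\sigma r/2$ touches $w^*$ from above, against Step 2. Hence $\bar w^*+\sigma|r|$ is a viscosity subsolution of the heat equation, and so is $\bar w^*$. In the same way, $\bar w_*$ is a supersolution.

On the parabolic boundary of $\{|(x',r)|<\frac12\}\times(-\frac14,0]$ these two bounded functions agree outside $\{r=0\}$, a set of zero caloric measure. By comparison, they coincide inside and solve the heat equation there. Consequently $w^*=w_*$, so $w$ extends continuously to the edge and $w_k\to w$ uniformly in $\QQ_{1/4}^-$.

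Since $0\in\partial\{u_k(\cdot,0)>0\}$, we have $w(0)=0$. The function $\bar w$ is even in $r$ and bounded by $1$. By its Taylor expansion and \eqref{eq:angular}, there is $q\in\RR^{N-1}$ with $|q|\le C$ and
\[
|w-q\cdot x'|\le C\rho^{1+\alpha'}\le\tfrac12\rho^{1+\alpha}\quad\text{ in }\QQ_\rho^-,
\]
for a small universal $\rho$. Let $e$ be the unit vector parallel to $(\vep_kq,1)$. For large $k$ we get $|\xi_k-x\cdot e|\le\vep_k\rho^{1+\alpha}$ in $\QQ_\rho^-$. The condition on $\chi_k$ follows from Remark \ref{rem:models}(a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Let the direction be $e_N$. For $|x'|<\frac14$ and $-\frac1{16}<t\le0$, let $g(x',t)\in[-\vep_0,\vep_0]$ be the largest $x_N$ at which $u$ vanishes. Put $z:=(x',g(x',t),t)$. The solution is $4\vep_0$-flat in $z+\QQ_{1/2}^-$, so Lemma \ref{lem:improve} can be iterated at $z$. We obtain a direction $e(z)$, with $|e(z)-e_N|\le C\vep_0$, in which the solution is $C\vep_0r^\alpha$-flat in $z+\QQ_r^-$ for every $r\le\frac12$. This gives \eqref{eq:expansion} and shows that $u=0$ below the graph of $g$. It also gives
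\[
|g(\tilde x',\tilde t)-g(x',t)-q(z)\cdot(\tilde x'-x')|\le C\|(\tilde x'-x',\tilde t-t)\|^{1+\alpha}\qquad\text{for }\tilde t\le t,
\]
where $q(z)$ is the slope of $e(z)^\perp$. Hence $g\in C^{1+\alpha,(1+\alpha)/2}$ locally.

For the last statement, let $(U_k,\chi_k)$ be the rescalings converging to the given blow-up. By Proposition \ref{prop:blowup}(iv), $u_k=\chi_k=0$ in $Q_2^-\cap\{x_N\le-\vep_0/2\}$ for large $k$. By uniform convergence, the caloric functions $P(x_N+\vep_0,y)-U_k$ and $U_k-P(x_N-\vep_0,y)$ are then nonnegative on $Q_2^-$. Their limits are positive in $\{y>0\}$. By (A3) they are nonnegative in $\QQ_1^-$, so $(U_k,\chi_k)$ is $\vep_0$-flat for large $k$.
\end{proof}

\section{Points of highest density}\label{sec:top}
Let $(U,\chi)$ be a variational solution in $\QQ$. By the strong maximum principle there is $T_0\in[\inf I,\sup I]$ such that $U=0$ for $t\le T_0$ and $U>0$ in $\{y>0,\ t>T_0\}$. The set
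\[
\Sigma:=\{z\in Q:\ t>T_0,\ u(z)=0,\ \Theta(z)=1\}
\]
is relatively closed in $Q\cap\{t>T_0\}$. Lemma \ref{lem:freq} below assigns to each of its points a vanishing order $\kappa\in[s,2s]$. The central result of the paper is that the largest value is rigid.

\begin{prop}\label{prop:rigid}
If $z_0\in\Sigma$ and $\kappa(z_0)=2s$, then $u=0$ and $\chi=1$ a.e. in $Q\cap\{t<t_0\}$.
\end{prop}

\subsection{The frequency function}
Let $z_0\in\Sigma$. Then $\rE\ge0$. By (A3) we have $U\ge cy^{2s}$ near $z_0$, and so $\rH\ge ce^{-s\tau}$. In particular $\omega/\rH$ is again of type $\omega$, with constants that now depend on $U$ but are locally uniform in $z_0$. We set
\[
\rn:=\rE/\rH\ge0,\qquad\rD:=\|\tU_\tau+\rn\tU\|^2/\rH .
\]

\begin{lem}\label{lem:freq}
For $z_0\in\Sigma$,
\begin{equation}\label{eq:freq}
\rn'\le-2\rD+\omega\,\rn,\qquad|(\log\rH)'+2\rn|\le2\sqrt\rD,\qquad\rR/\rH\le\sqrt\rD+\omega .
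\end{equation}
The limit $\kappa(z_0):=s+2\lim_{\tau\to\infty}\rn$ exists and lies in $[s,2s]$, and $\tau^{-1}\log\rH\to s-\kappa(z_0)$. The function $\kappa$ is upper semicontinuous on $\Sigma$. If $z_k\to z_0$ in $\Sigma$, $\kappa(z_k)\to\kappa(z_0)$ and $\tau_k\to\infty$, then
\begin{equation}\label{eq:pinch}
\sup_{\tau\ge\tau_k}|s+2\rn_{z_k}(\tau)-\kappa(z_0)|+\int_{\tau_k}^\infty\rD_{z_k}\rd\tau\to0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:Weiss}, $\langle\tU,\tU_\tau+\rn\tU\rangle=\frac12\rH'+\rE=-\rR+O(\omega)$. The Cauchy-Schwarz inequality gives the last two estimates in \eqref{eq:freq}. The first one follows from $\rR\ge0$ and
\[
\rH\,\rn'\le-2\|\tU_\tau\|^2-2\rn\langle\tU,\tU_\tau\rangle=-2\|\tU_\tau+\rn\tU\|^2+2\rn\langle\tU,\tU_\tau+\rn\tU\rangle .
\]
Hence $\rn\exp(\int_\tau^\infty\omega)$ is nonincreasing and $\rD$ is integrable. So $\kappa(z_0)$ exists and $\tau^{-1}\log\rH\to s-\kappa(z_0)$. The lower bound on $\rH$ gives $\kappa(z_0)\le2s$.

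Up to an error $\omega(\tau)$, the integral of $\rn_z$ over $(\tau,\tau+1)$ is continuous in $z$. Therefore $\limsup_k(s+2\rn_{z_k}(\tau_k))\le\kappa(z_0)$ whenever $z_k\to z_0$ in $\Sigma$ and $\tau_k\to\infty$. Together with the first inequality in \eqref{eq:freq}, this gives the semicontinuity and \eqref{eq:pinch}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}
In this subsection $z_0=0$ and $\kappa(0)=2s$, and constants may depend on $U$. We set
\[
U^r:=r^{-2s}U_{0,r},\qquad\lambda^r:=r^{-2s}(1-\chi_{0,r}),\qquad\mu^r:=u^r+\lambda^r\ge0 .
\]
Then $U^r$ satisfies \eqref{E1}, and it satisfies \eqref{eq:master} with $\lambda^r$ in place of $1-\chi$.

\begin{lem}\label{lem:decay}
(Decay estimate) There are $c_\infty,\gamma>0$ such that $U^r\to c_\infty y^{2s}$ in $L^{2,a}_{loc}(\{t<0\})$ as $r\to0$, and $\int_K\mu^r\le C_Kr^{2\gamma}$ for every compact $K\subset\{y=0,\ t<0\}$ and all small $r$.
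\end{lem}

\begin{proof}
Let $F:=e^{s\tau/2}\tU$, $\cB(f):=\|\nabla f\|^2-s\|f\|^2$ and $\phi_0:=y^{2s}/\|y^{2s}\|$. An integration by parts gives $\cB(f,\phi_0)=-b_0\int f\rd\fm_0$, where $b_0:=\partial_y^a\phi_0>0$. Put
\[
c(\tau):=\langle F,\phi_0\rangle,\qquad F^\perp:=F-c\,\phi_0,\qquad\rM(\tau):=\int F\rd\fm_0\ge0 .
\]
By (A3), $c(\tau)$ is bounded below by a positive constant. Since $\rn\ge\frac s2-\omega$, Lemma \ref{lem:Weiss} gives the first two of the relations
\[
\cB(F)\ge e^{s\tau}\rR-\omega,\qquad\tfrac12(\|F\|^2)'=-\cB(F)+O(\omega),\qquad c'=b_0\rM+O(\omega).
\]
The third one follows by testing \eqref{E1} with $\vartheta(t)\zeta y^{2s}G$, which vanishes on $\{y=0\}$. In particular $\|F\|$ is bounded and $c$ has a positive limit. For a suitable $\omega$, the function $J:=\cB(F)+b_0c\,\rM+\omega$ satisfies
\[
J\ge e^{s\tau}\rR+b_0c\,\rM,\qquad\cB(F^\perp)=\cB(F)+2b_0c\,\rM\le2J,\qquad(\|F^\perp\|^2)'\le-2J+\omega .
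\]

Every $f\in H^1(\fm)$ orthogonal to $\phi_0$ satisfies
\[
\|f\|^2\le C\Big[\cB(f)_++\Big(\int|f|\rd\fm_0\Big)^2\Big].
\]
Otherwise, by compactness, there would be $f\perp\phi_0$ with zero trace, $\|f\|=1$ and $\cB(f)\le0$, contradicting (A5). We apply this to $F^\perp$, whose trace is that of $F$ and hence nonnegative. We get $\|F^\perp\|^2\le C(J+J^2)$, and so $\|F^\perp\|^2\le CJ$ because $\|F\|$ is bounded. The differential inequality now gives $\|F^\perp\|^2+\int_\tau^\infty J\le Ce^{-\gamma\tau}$ for some $\gamma>0$. This is the claim, with $r=e^{-\tau/2}$.
\end{proof}

The next lemma says that $\mu^r$ cannot decay at this rate unless it is zero. We subtract from $U$ a caloric function with zero trace. This produces in \eqref{eq:master} a term which is \emph{linear} in $u$ and has a good sign, while the remaining errors are quadratic.

\begin{lem}\label{lem:growth}
(Growth estimate) Let $\gamma$ be as in Lemma \ref{lem:decay}. There are $m\ge6$, $\theta\in(0,\frac12)$ and $r_0>0$ such that, with $K:=\{(x,t):t\ge-4,\ |x|^2\le4m(-1-t)\}$,
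\[
\int_K\mu^r\le\theta^{-\gamma}\int_K\mu^{\theta r}\qquad\text{for all }r<r_0 .
\]
\end{lem}

\begin{proof}
Set $\gamma':=\gamma/4$ and $b:=\frac N2+s+\gamma'$. Fix an integer $m\ge6$ such that
\begin{equation}\label{eq:m}
mq^2-(b+\gamma'+3)q+\gamma'\ge\gamma'/2\qquad\text{for all }q\in\RR .
\end{equation}
Then fix $p>2(N+6)$ with $2sp/(N+2+2s)\ge2m+1$. The number $\theta$ will be chosen at the end. Constants called $C_1$ do not depend on $\theta$ or $r$; the other constants may depend on $\theta$. We drop the superscript $r$, and $o(1)$ refers to $r\to0$ with $\theta$ fixed.

\smallskip
\emph{Step 1: choice of a domain.} For $l\in[0,1]$ let $t_l:=-(2-l)\theta^2$ and
\[
\Omega_l:=\{(x,t):\ t>-5-l,\ |x|^2<4m(t_l-t)\},\qquad\cM(l):=\int_{\Omega_l}\mu .
\]
We put $\cM(l):=\cM(1)$ for $l>1$. We have $K\subset\Omega_0$ and $\Omega_1\cap\{t\ge-4\theta^2\}\subset D_\theta K$. For $l<l'$, the distance from $\Omega_l$ to the complement of $\Omega_{l'}$ is at least $c(l'-l)$. By Lemma \ref{lem:decay}, $\cM(1)=o(1)$.

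Let $d$ be the largest $l\in[0,1]$ such that $\cM(l)\ge l^p$. Then $d=o(1)$ and
\begin{equation}\label{eq:d}
\cM(d)=d^p,\qquad\cM(l)\le l^p\quad\text{for }l\ge d .
\end{equation}
If $d=0$, then $\mu=0$ a.e. in $K$ and there is nothing to prove. So we assume $d>0$.

\smallskip
\emph{Step 2: decomposition of $U$.} With $\cP$ the Poisson operator of (A4), we write
\[
U=W+H,\qquad W:=\cP[u\one_{\Omega_{3d}}],\qquad h:=\partial_y^aH .
\]
The function $H$ is caloric and has zero trace on $\Omega_{3d}$. We claim that
\begin{equation}\label{eq:h}
\|h-2sc_\infty\|_{C^1(\Omega_{2d})}=o(1),\qquad\sup_{\Omega_{3d}}u\le Cd^{2m+1}.
\end{equation}

Split $H=H_0+H_1$, with $H_1:=\cP[u\one_{\Omega_1\setminus\Omega_{3d}}]$. By (A2), $u$ is bounded on $\Omega_1$, so $\int_{\Omega_1}u^2=o(1)$. Hence $H_0=U-\cP[u\one_{\Omega_1}]$ tends to $c_\infty y^{2s}$ in $L^{2,a}_{loc}$. It has zero trace on $\Omega_1$, so by (A1) $H_0/y^{2s}\to c_\infty$ in $C^1$ above $\Omega_{1/2}$, for bounded $y$. For $H_1$ we use dyadic shells, (A4) and \eqref{eq:d}. Above $\Omega_{2d}$, the function $H_1/y^{2s}$ and its first derivatives in $(x,t)$ are bounded by
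\[
C\sum_{j\ge0,\ 2^jd\le1}(2^jd)^{-N-6}\cM(6\cdot2^jd)\le C\cM(1)^{1/2}\sum_{j\ge0,\ 2^jd\le1}(2^jd)^{p/2-N-6}=o(1).
\]
This proves the first estimate in \eqref{eq:h}.

The same argument gives $U\le Cy^{2s}+\cP[u\one_{\Omega_{5d}}]$ above $\Omega_{4d}$, for $y\le1$. We apply (A2) in a cylinder of radius $\sigma\le cd$ around a point $z\in\Omega_{3d}$. Since $\cP$ is an $L^1$ contraction for each $y$,
\[
u(z)\le C\sigma^{2s}+C\sigma^{-N-2}\cM(5d)\le C\sigma^{2s}+C\sigma^{-N-2}d^p .
\]
The choice $\sigma=d^{p/(N+2+2s)}$ proves the second estimate.

\smallskip
\emph{Step 3: a weighted inequality.} Let $\vartheta\ge0$ be smooth, with $\vartheta=1$ on $(-\infty,-4]$ and $\vartheta=0$ on $[-3,\infty)$. Set
\[
T:=t_{2d}-t,\qquad q:=\frac{|X|^2}{4mT},\qquad\psi:=1-q,\qquad\varphi:=(t+5+2d)_+^m\,\vartheta(t/\theta^2)\,T^{-b}\psi_+^m .
\]
The function $\varphi$ is bounded in $C^4$ uniformly in $d$, and its trace is supported in $\overline{\Omega_{2d}}$. Write $\Lambda:=\varphi_t+\Delta_x\varphi$ and $\mathcal D:=\varphi\partial_t+\nabla\varphi\cdot\nabla$.

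If $F$ is caloric and smooth in $(x,t)$, an integration by parts gives $B_\varphi(F)=-2\int\partial_y^aF\,\mathcal DF$. We apply this to $W$ and to $W+H$, after mollifying $W$ in $(x,t)$. Since $H$ has zero trace, the difference of the two results is $-2\int h\,\mathcal DW$. We move the derivatives onto $h$ and $\varphi$ and then remove the mollification. This is allowed because, by (A1), $H$ and $W=U-H$ belong to $H^{1,a}$ near $\mathrm{supp}\,\varphi$. We find
\begin{equation}\label{eq:B1}
B_\varphi(U)=B_\varphi(W)+2\int u\,(h\Lambda+\mathcal Dh).
\end{equation}
Since $D^2\log\varphi\ge-\frac1T(\frac1{2\psi}+\frac q{\psi^2})\mathrm{Id}$, we have
\begin{equation}\label{eq:B2}
B_\varphi(W)\ge-\int y^ag|\nabla W|^2,\qquad g:=\varphi_t+\Delta_a\varphi+\frac\varphi T\Big(\frac1\psi+\frac{2q}{\psi^2}\Big).
\end{equation}
The function $W$ satisfies \eqref{E1} with $\nu-h$ in place of $\nu$. Testing with $gW$ and using $u\nu=0$,
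\begin{equation}\label{eq:B3}
\int y^ag|\nabla W|^2=\int hug+\frac12\int y^aW^2(g_t+\Delta_ag).
\end{equation}
By (A4), \eqref{eq:h} and \eqref{eq:d}, the last term is at most $C\int_{\Omega_{3d}}u^2\le Cd^{2m+1}\cM(d)$. Inserting \eqref{eq:B1}--\eqref{eq:B3} into \eqref{eq:master}, we obtain
\begin{equation}\label{eq:key}
\int\big[hu\,(2\Lambda-g)+\lambda\Lambda+2u\,\mathcal Dh\big]\le Cd^{2m+1}\cM(d).
\end{equation}

\smallskip
\emph{Step 4: conclusion.} On $\{y=0\}$ we have $\Delta_a\varphi=\Delta_x\varphi-(1-s)\varphi/(T\psi)$, so $g=\Lambda+\frac\varphi T(\frac s\psi+\frac{2q}{\psi^2})$. For $t\le-4\theta^2$ the two time cut-offs in $\varphi$ are nondecreasing. A direct computation then gives
\[
\Lambda\ge\frac\varphi{T\psi^2}\Big(b\psi^2-\frac N2\psi+mq^2-q\Big).
\]
Note that $b\psi^2-(\frac N2+s)\psi=\gamma'\psi-bq\psi\ge\gamma'-(b+\gamma')q$. By \eqref{eq:m},
\[
\Lambda\ge2\Lambda-g\ge\frac{\gamma'}2\,\frac\varphi{T\psi^2}\qquad\text{for }t\le-4\theta^2 .
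\]
In the same region $|\mathcal Dh|\le o(1)\,\varphi/(T\psi^2)$, by \eqref{eq:h}. On the part of $\mathrm{supp}\,\varphi$ where $t\ge-4\theta^2$, we have $\theta^2\le T\le3\theta^2$. There the integrand in \eqref{eq:key} is bounded in absolute value by $C_1\theta^{-2b-2}\mu$. Setting
\[
A:=\int_{\{t\le-4\theta^2\}}\frac{\varphi\,\mu}{T\psi^2},\qquad S:=\int_{D_\theta K}\mu,
\]
we conclude that $A\le C_1\theta^{-2b-2}S+Cd^{2m+1}\cM(d)$.

On $\Omega_d\cap\{t\le-4\theta^2\}$ the weight in $A$ is at least $cd^{2m}$. Hence $\cM(d)\le S+Cd^{-2m}A$. Since $d=o(1)$, the error term can be absorbed, and $A\le C_1\theta^{-2b-2}S$ for small $r$. On $K$ we have $\frac12\le T\le4$ and $\psi\ge\frac17$, so $\int_K\mu\le C_1A$. By scaling, $S=\theta^{N+2+2s}\int_K\mu^{\theta r}$. Therefore
\[
\int_K\mu^r\le C_1\theta^{-2\gamma'}\int_K\mu^{\theta r}\qquad\text{for }r<r_0(\theta).
\]
It remains to choose $\theta$ with $C_1\le\theta^{-\gamma/2}$.
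\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
For $r<r_0$, Lemmas \ref{lem:growth} and \ref{lem:decay} give $\int_K\mu^r\le C\theta^{-j\gamma}(\theta^jr)^{2\gamma}$ for all large $j$. So $\mu^r=0$ a.e. in $K$. Hence $u=0$ and $\chi=1$ a.e. in the open set $\{|x-x_0|^2<t_0-t<r_0^2\}$. At the points of this set with $t>T_0$ we have $\Theta=1$ and, by (A1), $\rH\le Ce^{-s\tau}$. They therefore belong to $\Sigma_*:=\{z\in\Sigma:\kappa(z)=2s\}$.

By Lemma \ref{lem:freq}, $\Sigma_*$ is relatively closed in $Q\cap\{t>T_0\}$. Consider a segment from $z_0$ to any point of $Q\cap\{T_0<t<t_0\}$. By what we just proved, each point of $\Sigma_*$ on the segment is followed by a short subsegment contained in $\Sigma_*$. By closedness, the whole segment lies in $\Sigma_*$. Thus $u=0$ for $t<t_0$. By Remark \ref{rem:models}(a), $\chi$ is a nonincreasing function of $t$ alone there. It equals $1$ just before $t_0$, hence at all earlier times.
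\end{proof}

\section{Dimension estimates}\label{sec:dim}
We now estimate the points not covered by Proposition \ref{prop:rigid}.

\begin{prop}\label{prop:dim}
The sets $S_1:=\{z\in\Sing:\Theta(z)<1\}$ and $S_2:=\{z\in\Sigma:\kappa(z)<2s\}$ have parabolic dimension at most $N$.
\end{prop}

\begin{lem}\label{lem:cover}
Let $S\subset\RR^N\times\RR$ satisfy $\dim_{\rm par}S>N$, and let $f:S\to\RR$. Then there are $z_0\in S$, radii $r_k\to0$ and points $z_k^i=z_0+D_{r_k}\hat z_k^i\in S$, $i=1,\dots,N$, such that
\[
f(z_k^i)\to f(z_0),\qquad\hat z_k^i\to\hat z^i=(\hat x^i,\hat t^i),\qquad\hat t^i<0,
\]
and $\hat z^1,\dots,\hat z^N$ are linearly independent.
\end{lem}

\begin{proof}
Assume not, and fix $\eta\in(0,1)$. By compactness, every $z_0\in S$ has a $\sigma>0$ with the following property. For each $r<\sigma$, the set
\[
\big\{\hat z:\ \|\hat z\|\le1,\ \hat t\le-\eta^2,\ z_0+D_r\hat z\in S,\ |f(z_0+D_r\hat z)-f(z_0)|<\sigma\big\}
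\]
lies within Euclidean distance $\eta$ of a linear subspace of dimension $N-1$. In the unit cylinder, such a neighborhood is covered by $C\eta^{1-N}$ Euclidean balls of radius $\eta$. So it is covered by $C\eta^{-N}$ sets of parabolic diameter $\eta$, and the same is true for the slab $\{|\hat t|\le\eta^2\}$.

Split $S$ into countably many pieces on each of which one value of $\sigma$ works, $f$ oscillates less than $\sigma$, and the diameter is less than $\sigma$. Take a subset of a piece with diameter at most $r<\sigma$. Choose $z_0$ in it, with time within $\eta^2r^2$ of the supremum. By the above, the subset is covered by $C\eta^{-N}$ sets of diameter $\eta r$, where $C=C(N)$. Iterating, we get $\dim_{\rm par}S\le N+\log C/\log(1/\eta)$. Letting $\eta\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dim}]
\emph{Step 1: the set $S_1$.} Suppose $\dim_{\rm par}S_1>N$ and apply Lemma \ref{lem:cover} with $f=\Theta$. Let $(V,\chi_0)$ be a blow-up at $z_0$ along $r_k$. Since $\frac12\le\Theta(z_0)<1$, we have $V\not\equiv0$ in $\{t<0\}$. For any $\tau_k\to\infty$, the argument of Proposition \ref{prop:blowup}(iii) and \eqref{eq:Weiss} give
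\[
2\int_{\tau_k}^\infty\|\partial_\tau\tU_{z_k^i}\|^2\rd\tau\le1+\rE_{z_k^i}(\tau_k)-\Theta(z_k^i)\to0 .
\]
So $V$ is $s$-homogeneous about each $\hat z^i$. The vectors $\hat x^i$ span at least $N-1$ dimensions. By Remark \ref{rem:split}, after a rotation $V=V(x_N,y)$ for $t<0$. Its trace is a multiple of $|x_N|^s$ on each side of $\{x_N=0\}$. Up to a reflection, Proposition \ref{prop:blowup}(ii) gives $(V,\chi_0)=(P,\one_{\{x_N>0\}})$. By Proposition \ref{prop:flat}, $z_k^1$ is regular for large $k$, a contradiction.

\smallskip
\emph{Step 2: frequency blow-ups on $S_2$.} Suppose $\dim_{\rm par}S_2>N$ and apply Lemma \ref{lem:cover} with $f=\kappa$. Write $\kappa=\kappa(z_0)$, $\tau_k:=-2\log r_k$, $\rH_k:=\rH_{z_0}(\tau_k)$ and
\[
U_k:=\rH_k^{-1/2}r_k^{-s}U_{z_0,r_k},\qquad\lambda_k:=\rH_k^{-1}(1-\chi_{z_0,r_k}).
\]
Then $U_k$ satisfies \eqref{E1}, and \eqref{E2} with $-\lambda_k$ in place of $\chi$. By \eqref{eq:freq}, $\rH(\tau_k+\tau)/\rH_k\to e^{(s-\kappa)\tau}$ locally uniformly in $\tau$. Moreover, locally in $\{t<0\}$,
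\begin{equation}\label{eq:Z0}
\lambda_k\to0\ \text{ in }L^1,\qquad\cZ_0U_k-\kappa U_k\to0\ \text{ in }L^{2,a}.
\end{equation}
Since $\cA(\tU)=\rn\rH+\rR+O(\omega)$, the functions $\rH_k^{-1/2}\tU(\cdot,\tau_k+\cdot)$ are bounded in $L^2_{loc}(\RR;H^1(\fm))$. Their $\tau$-derivatives are bounded in $L^2_{loc}(\RR;L^2(\fm))$. By (A5) they are precompact in the latter space.

Hence, along a subsequence, $U_k\to V$ in $L^{2,a}_{loc}$ and weakly in $H^{1,a}_{loc}$ in $\{t<0\}$, and smoothly in $\{y>0\}$. The limit is nonnegative, nontrivial, caloric and $\kappa$-homogeneous. By the energy bound, $y^{1/2}\nabla U_k$ converges strongly in $L^{2,a}_{loc}$.

For $t<\hat t^i$, the Gaussian centered at $\hat z_k^i$ is bounded by a multiple of the one centered at $0$, locally uniformly in $t$, because $\hat t^i<0$. So $\rH_{z_k^i}(\tau_k+\tau)\le C\rH_k$ locally uniformly in $\tau$. By \eqref{eq:pinch}, $\cZ_{\hat z^i}U_k-\kappa U_k\to0$ in $L^{2,a}_{loc}(\{t<\hat t^i\})$. From now on we work in $\{t<\min_i\hat t^i\}$. Subtracting from \eqref{eq:Z0},
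\begin{equation}\label{eq:strong}
\hat x^i\cdot\nabla_xU_k+2\hat t^i\partial_tU_k\to0\quad\text{ in }L^{2,a}_{loc},\qquad i=1,\dots,N .
\end{equation}
By Remark \ref{rem:split}, $V$ is independent of $t$ and invariant along $L:=\mathrm{span}\{\hat x^i\}$. If $L=\RR^N$, then $V=cy^\kappa$, and the equation forces $\kappa=2s$, which is excluded. So we may assume $L=\{x_N=0\}$. The $N$ independent vectors $(\hat x^i,2\hat t^i)$ then span $L\times\RR$. By \eqref{eq:strong}, $\partial_tU_k$ and $\nabla_{x'}U_k$ tend to $0$ strongly.

\smallskip
\emph{Step 3: strong convergence away from the edge.} By \eqref{eq:Z0} and Step 2, $x_N\partial_NU_k$ converges strongly. So $\nabla_xU_k$ converges strongly in $\{x_N\ne0\}$. The identity \eqref{E2} with $\Psi=y\phi\,e_y$ reads
\[
\int y^a\phi\big[(1-a)U_y^2-(1+a)|\nabla_xU|^2\big]=\int y^{1+a}\big[|\nabla U|^2\phi_y-2U_y\nabla U\cdot\nabla\phi-2\phi\,U_tU_y\big].
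\]
It holds for $U_k$ and, by (A6), for $V$. The right-hand sides converge. Taking $\phi$ supported in $\{x_N\ne0\}$, we see that $\partial_yU_k$ also converges strongly there. Thus $\nabla U_k\to\nabla V$ strongly away from $\{x_N=y=0\}$.

\smallskip
\emph{Step 4: conclusion.} We test \eqref{E1} with $U_k\phi$, where $\phi$ vanishes near $\{x_N=y=0\}$, and pass to the limit. This gives $v\,\partial_y^aV=0$ for $x_N\ne0$. In polar coordinates $V=r^\kappa f(\theta)$, where $f>0$ in $(0,\pi)$ and
\[
-(\sin^a\theta\,f')'=\kappa(\kappa+a)\sin^a\theta\,f,
\]
with a Dirichlet or a Neumann condition at each endpoint. So $f$ is the first eigenfunction of one of four Sturm-Liouville problems. These first eigenfunctions are the angular parts of $1$, $P(\pm x_N,y)$ and $y^{2s}$. The map $\kappa\mapsto\kappa(\kappa+a)$ is positive and increasing for $\kappa\ge s$. Since $s\le\kappa<2s$, up to a reflection $V=cP$ with $c>0$.

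Finally, we use \eqref{E2} with $\Psi=\phi\,e_N$, where $\phi$ depends only on $(x',t)$ near $\{x_N=y=0\}$. Near that set the integrand is $2y^a\partial_NU_k(\phi\,\partial_tU_k+\nabla_{x'}U_k\cdot\nabla_{x'}\phi)$, which tends to $0$ in $L^1$. Elsewhere we use Step 3, and we recall that $\lambda_k\to0$. So $(cP,0)$ satisfies \eqref{E2} for these fields. By Remark \ref{rem:models}(b), this means $\int_{\{x_N=y=0\}}\phi\rd x'\rd t=0$ for every such $\phi$, which is false.
\end{proof}

\section{Proof of Theorem \ref{thm:main}, Theorem \ref{thm:Cauchy} and Corollary \ref{cor:unique}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The convergence follows from Proposition \ref{prop:Holder} and Lemma \ref{lem:compact}. Let $(U,\chi)$ be any variational solution. Let $T_1$ be the supremum of the times of the points of $\Sigma$ with $\kappa=2s$, and set $T_1:=T_0$ if there are none. By Proposition \ref{prop:rigid}, $u=0$ for $t<T_1$. By Remark \ref{rem:models}(a) there is $T_*\le T_1$ such that $\chi=1$ for $t<T_*$ and $\chi=0$ for $T_*<t<T_1$.

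By the Lebesgue density theorem for parabolic cylinders, a.e. point of $\{u=0,\ \chi=1,\ t>T_1\}$ has $\Theta=1$. Such points belong to $S_2$, which is a null set by Proposition \ref{prop:dim}. This proves (i).

We have $\Sing\subset\{t=T_1\}\cup S_1\cup S_2$, and each of these sets has parabolic dimension at most $N$. The statements on time slices follow by slicing a covering, since a set of parabolic diameter $r$ meets only a time interval of length $r^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Cauchy}]
\emph{Step 1: the positivity set.} Existence and H\"older continuity up to $t=0$ follow from Proposition \ref{prop:Holder}. Let $U$ be a limit solution, and let $\chi$ be given by Lemma \ref{lem:compact}. Away from $\mathrm{supp}\,U_0$, the extension of $U_\delta$ by zero to $t<0$ still solves \eqref{eq:P}. Hence $(U,\chi)$, extended by $(0,0)$, is a variational solution there. By Proposition \ref{prop:blowup}(iv), $u=\chi=0$ near each point of $\{y=0,\ t=0\}$ outside $\mathrm{supp}\,U_0$. In particular $T_*=0$ in every large cylinder, and so $\chi=\one_{\{u>0\}}$.

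By (A2), $U\to0$ as $|x|\to\infty$, locally uniformly in time. So the translates of $(U,\chi)$ along $|x_k|\to\infty$ subconverge to a pair $(0,\chi_\infty)$ with $\chi_\infty=0$ for $t<0$. By Remark \ref{rem:models}(a), $\chi_\infty\equiv0$. Proposition \ref{prop:blowup}(iv) then shows that $\{u>0\}$ is bounded on bounded time intervals. Let $A$ be the closure of $\{u>0\}$ in $\{t\ge0\}$. We have shown that $A\cap\{t\le T\}$ is compact for every $T$, and that $A\cap\{t=0\}\subset\mathrm{supp}\,U_0$.

\smallskip
\emph{Step 2: the first contact.} Let $V$ be a limit solution with $U_0\prec V_0$. For $\eta>0$ set $\mathcal C:=\overline{B_\eta}\times[0,\eta]$. For $\xi\in\mathcal C$ let $V^\xi:=V_{\xi,1}$ be the translate of $V$. If $\eta$ is small, then $(1+\eta)U_0<V^\xi(\cdot,0)$ on $\mathrm{supp}\,U_0$ for all $\xi\in\mathcal C$.

Let $t_1$ be the infimum of the times of the points $z\in A$ such that $v$ has a zero in $z+\mathcal C$. By Step 1, $t_1>0$, and $t_1$ is attained if it is finite. For $t<t_1$, both $U$ and $V^\xi$ satisfy the Neumann condition wherever $u>0$. So the bounded function $((1+\eta)U-V^\xi)_+$ is a subsolution with zero initial value. By the maximum principle,
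\begin{equation}\label{eq:order}
(1+\eta)U\le V^\xi\qquad\text{for }t\le t_1,\ \xi\in\mathcal C .
\end{equation}
If $t_1=\infty$, we take $\xi=0$ and the proof is complete. Otherwise, there are $z_1\in A$ with time $t_1$, and $\xi\in\mathcal C$, such that $v$ vanishes at $z_2:=z_1+\xi$. By \eqref{eq:order}, $u(z_1)=0$. So $z_1$ is a free boundary point of $U$, and its density satisfies $\Theta(z_1)\ge\frac12$.

\smallskip
\emph{Step 3: $\Theta(z_1)<1$.} Let $T:=t_2-t$ and $R^2:=16(N+2)/s$. A direct computation shows that
\[
T^{s/4}\Big(1-\frac{|x-x_2|^2+y^2}{R^2T}\Big)_+^2
\]
is a subsolution of the Neumann problem. Suppose that $v>0$ in $\{|x-x_2|^2\le R^2T\}$ for all small $T>0$. Comparison then gives $v(x_2,t)\ge cT^{s/4}$, which contradicts $v(x_2,t)\le CT^{s/2}$. Hence $v$ has zeros $q_k=z_2+(x_k,-r_k^2)$ with $r_k\to0$ and $|x_k|\le Rr_k$.

By the definition of $t_1$, we have $u=0$, and so $\chi=0$ a.e., in $(q_k-\mathcal C)\cap\{0<t<t_1\}$. The cylinder $q_k-\mathcal C$ contains the point $z_1+(x_k,-r_k^2)$. It therefore contains a fixed fraction of the parabolic cylinder of radius $r_k/2$ around that point. So a blow-up $(\bar U,\bar\chi)$ of $(U,\chi)$ at $z_1$ along $r_k$ has $\bar\chi=0$ on a subset of $\{t<0\}$ of positive measure. By Proposition \ref{prop:blowup}(i), $\Theta(z_1)<1$.

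\smallskip
\emph{Step 4: contradiction.} Since $\frac12\le\Theta(z_1)<1$, we have $\bar U\not\equiv0$ in $\{t<0\}$. For the same reason, $\bar\chi(\cdot,t)$ takes both values $0$ and $1$ for a.e. $t<0$. Let $(\bar V,\bar\chi')$ be a blow-up of $V$ at $z_2$ along the same radii. By \eqref{eq:order}, $(1+\eta)\bar U\le\bar V$ for $t<0$. Lemma \ref{lem:Picone} gives $\bar U=\lambda\bar V$ with $\lambda<1$, and $\nabla_x(\bar\chi-\lambda^2\bar\chi')=0$. Then $\bar\chi(\cdot,t)$ has oscillation at most $\lambda^2<1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
Fix a point $Z$. Let $I_\lambda$ be the convex hull of the values at $Z$ of all limit solutions with datum $U_0^\lambda$. By Theorem \ref{thm:Cauchy}, the intervals $I_\lambda$ have disjoint interiors. So all but countably many of them are single points. Letting $Z$ range over a countable dense set proves the first statement.

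For the second statement, let $U$ and $V$ be limit solutions with datum $U_0$. By scaling, $R^sV(X/R,t/R^2)$ is a limit solution with datum $R^sU_0(\cdot/R)$. It thus lies above $U$ for every $R>1$. Letting $R\to1$ gives $U\le V$, and by symmetry $U=V$.
\end{proof}

\begin{rem}\label{rem:sharp}
The bound in Theorem \ref{thm:main}(ii) is attained. Let $c_0>0$ be the trace at $t=1$ of the solution to the Neumann problem with datum $y^{2s}$. Consider the $x$-independent solutions to \eqref{eq:P} with data $\delta\theta_\delta+y^{2s}+\sigma$, where $\sigma\in[0,\delta]$. For $\sigma=0$ the solution is \eqref{eq:example}. For $\sigma=\delta$ the reaction is inactive, and $u_\delta(1)\ge c_0$. By continuous dependence we can choose $\sigma=\sigma(\delta)$ with $u_\delta(1)=c_0/2$.

Any limit of these solutions lies between $y^{2s}$ and the Neumann solution, and has $u(1)=c_0/2$. If $u$ were positive on $(0,1)$, the limit would be the Neumann solution, and $u(1)=c_0$. So $\Gamma$ contains a hyperplane $\{t=t_*\}$ with $0<t_*<1$. This hyperplane consists of singular points and has parabolic dimension $N$. We do not know whether the bound is attained for data in $\mathcal T$.
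\end{rem}

\appendix
\section{}
We list the standard facts used in the paper.

\smallskip
\noindent\textbf{(A1)} Let $V$ be continuous and caloric in $\QQ_1^-$. If $\partial_y^aV=0$ weakly on $Q_1^-$, then $V$ is smooth and even in $y$. If $V=0$ on $Q_1^-$, the same is true for $V/y^{2s}$, which solves the Neumann problem with weight $y^{2-a}$. In both cases, all derivatives in $\QQ_{1/2}^-$ are bounded in terms of $\|V\|_{L^{2,a}(\QQ_1^-)}$. See \cite{AFV}.

\smallskip
\noindent\textbf{(A2)} If $U\ge0$ satisfies \eqref{E1} with $\nu\ge0$, it is a subsolution of the Neumann problem. Hence $\sup_{\QQ_{r/2}^-}U\le Cr^{-N-3-a}\int_{\QQ_r^-}y^aU$, see \cite{CS}. A continuous subsolution with polynomial growth lies below the solution to the Neumann problem with the same initial datum.

\smallskip
\noindent\textbf{(A3)} (Hopf lemma) Let $F$ be continuous in $\QQ_2^-$, and assume that in $\{y>0\}$ it is a positive supersolution. Then $F\ge cy^{2s}$ in $\QQ_1^-$ for some $c>0$. For large $k$, the same holds for continuous supersolutions $F_k$ which converge uniformly to $F$ and are nonnegative on $Q_2^-$. To see this, compare with a small multiple of
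\[
y^{2s}+Ky^2-|x-x_0|^2-(t_0-t),\qquad K:=\tfrac{N+1}{1+a},
\]
in the box $\{|x-x_0|<\frac12,\ t_0-\frac14<t\le t_0,\ 0<y<y_0\}$, where $y_0^{2s}+Ky_0^2\le\frac18$. This function is a subsolution, is nonpositive on $\{y=0\}$, and is at most $-\frac18$ on the sides and at the initial time.

\smallskip
\noindent\textbf{(A4)} The Poisson operator $\cP$ is the convolution in $(x,t)$ with
\[
c_{N,s}\,y^{2s}\,t^{-N/2-1-s}e^{-(|x|^2+y^2)/(4t)}\,\one_{\{t>0\}},
\]
a kernel of mass one for each $y>0$; see \cite{NS,ST}. So, for each $y$, $\cP$ is a contraction on $L^1$ and on $L^2$. For bounded $f$, the function $\cP[f]$ is caloric and has trace $f$ at the continuity points of $f$. On bounded sets, the kernel divided by $y^{2s}$ and its first derivatives in $(x,t)$ are bounded by $C\|(x,t)\|^{-N-6}$.

\smallskip
\noindent\textbf{(A5)} The embedding $H^1(\fm)\subset L^2(\fm)$ is compact. If $f\in H^1(\fm)$ has zero trace, then $\|\nabla f\|^2\ge s\|f\|^2$, with equality only for multiples of $y^{2s}$. Both facts follow from the Hermite-Laguerre expansions in \cite{AT}.

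\smallskip
\noindent\textbf{(A6)} For fixed $\delta$, a bounded weak solution to \eqref{eq:P} has bounded Neumann data. Since $s<\min\{2s,1\}$, Duhamel's formula and (A1) show that it belongs to $C^{s,s/2}_{loc}$. For the Cauchy problem with datum in $\mathcal T$, this holds globally and up to $t=0$. As $\beta$ is Lipschitz, difference quotients in $(x,t)$ solve a linear problem with a bounded Robin coefficient. The Caccioppoli and trace inequalities then give $\nabla U_t,\nabla\nabla_xU\in L^{2,a}_{loc}$. So we may test the equation with $\varphi U_t$, and with $\Psi\cdot\nabla U$ when $\Psi$ has no $y$-component. This gives \eqref{E3} and, for such $\Psi$, \eqref{E2}, with $\chi=\Phi(u/\delta)$.

For $\Psi=y\phi\,e_y$, the identity \eqref{E2} holds for every caloric function in $H^{1,a}_{loc}$. Indeed, after integrating by parts in $\{y>\sigma\}$, the boundary term is at most $C\sigma^{1+a}\int_{\{y=\sigma\}\cap\,\mathrm{supp}\,\phi}|\nabla U|^2\rd x\rd t$. This tends to zero along a sequence $\sigma\to0$.

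\end{document}
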